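# A proof of the Hall–Ho heat flow conjectures for random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hall and Ho conjectured that applying the heat flow to the characteristic polynomial of a deformed elliptic Gaussian matrix has the same limiting effect on the zeros as changing the covariance of the matrix. They made a parallel conjecture for Brownian motions on $GL_N(\mathbb C)$. We prove both conjectures for all parameters and all initial matrices, with a polynomial rate that is uniform in the initial matrix. In particular, the forward heat flow takes the characteristic polynomial of a GUE matrix to the circular law. We also prove universality for matrices with i.i.d. entries, and show that in most complex time directions most zeros follow the predicted trajectories.

## 1. Introduction

### The conjectures

For $s>0$ and $\gamma\in\mathbb C$ with $|\gamma|\le s$, let $Z_t$ be the centred Brownian motion in $M_N(\mathbb C)$ with
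$$\mathbb E\,(Z_t)_{ij}\overline{(Z_t)_{kl}}=\frac{st}N\delta_{ik}\delta_{jl},\qquad \mathbb E\,(Z_t)_{ij}(Z_t)_{kl}=\frac{\gamma t}N\delta_{il}\delta_{jk}.$$
Thus $Z_1$ is Ginibre for $\gamma=0$ and GUE for $\gamma=s$. Given $A\in M_N(\mathbb C)$, there are two models.

* **Additive:** $X_t=Z_t$, $\;M_\gamma=A+X_1$, $\;\mathcal H=-\frac1{2N}\partial_z^2$.
* **Multiplicative:** $dX_t=X_t\,dZ_t$ (Itô) with $X_0=I$, $\;M_\gamma=e^{\gamma/2}AX_1$, $\;\mathcal H=-\frac1{2N}\big(z^2\partial_z^2-(N-2)z\partial_z-N\big)$.

In the second model $e^{\gamma/2}X_1$ is Brownian motion on $GL_N(\mathbb C)$, and it is unitary when $\gamma=-s$. The parameter $\tau$ of Hall and Ho is $s-\gamma$ in the first model and $s+\gamma$ in the second.

Fix $|\gamma_0|\le s$ and put
$$q_\gamma(z)=e^{(\gamma-\gamma_0)\mathcal H}\det(z-M_{\gamma_0}).$$
This polynomial is monic of degree $N$. Let $\nu_\gamma$ be the empirical measure of its zeros.

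Suppose $A=A_N$ converges in $*$-moments. The *heat flow conjecture* [HH, Conjecture 2.3] says that, in the additive model and for every $|\gamma_1|\le s$, the measure $\nu_{\gamma_1}$ converges almost surely to the limiting eigenvalue distribution of $M_{\gamma_1}$. The *multiplicative heat flow conjecture* [HH, §2] is the same statement for the second model with unitary $A_N$.

### Previous results

Hall and Ho proved the identity $\mathbb E|q_\gamma(z)|^2=\mathbb E|\det(z-M_\gamma)|^2$ and convergence of holomorphic moments. The strongest results I know are due to Assiotis [A], who proved the additive conjecture in two cases:

1. $A_N$ is a scalar plus an elliptic Gaussian matrix, and both total covariances are nondegenerate. This reduces to $A_N=0$ and $|\gamma_0|,|\gamma_1|<s$.
2. Up to rotation and translation, $A_N$ is bounded and Hermitian and $\gamma_1=s$.

These cases include neither the flow from the semicircle law to the circular law, nor a general $A_N$, nor the multiplicative model. Universality is raised as a question in [A]. Polynomials with independent coefficients or independent roots are treated in [HHJK] and [J].

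### New results

Write $\|\cdot\|_m$ for the $L^m(\mathbb P)$ norm.

**Theorem 1.** Consider either model. Let $\varphi\in C_c^2(\mathbb C)$, constant near $0$ in the multiplicative model. For every $m\ge1$ there is $C=C(s,\varphi,m)$ such that, for all $N$, all $A\in M_N(\mathbb C)$ and all $|\gamma_0|,|\gamma_1|\le s$,
$$\Big\|\int\varphi\,d\nu_{\gamma_1}-\mathbb E\,\frac1N\sum_j\varphi\big(\lambda_j(M_{\gamma_1})\big)\Big\|_m\le CN^{-1/143}.$$

The exponent is not optimised. In Theorems 2–4, $A_N$ is independent of the Brownian motion and converges almost surely in $*$-moments to an element $a$ of a tracial von Neumann algebra. Let $x_\gamma$ be the large-$N$ limit of $X_1$, taken $*$-free from $a$. Let $\mu_\gamma$ be the Brown measure of $a+x_\gamma$, respectively $e^{\gamma/2}ax_\gamma$.

**Theorem 2 (both conjectures hold).** For all $|\gamma_0|,|\gamma_1|\le s$, both $\nu_{\gamma_1}$ and the empirical eigenvalue measure of $M_{\gamma_1}$ converge weakly almost surely to $\mu_{\gamma_1}$.

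For example, if $H_N$ is a standard GUE matrix, the zeros of $e^{\partial_z^2/2N}\det(z-H_N)$ obey the circular law. The eigenvalue statement for the multiplicative model was proved in [BCKP] for $|\gamma|<s$ and bounded invertible initial conditions. Our proof is independent of theirs and needs neither restriction.

**Theorem 3.** The potential $S(z,\gamma)=\int\log|z-\zeta|^2d\mu_\gamma(\zeta)$ is $C^1$ for $|\gamma|<s$ (and $z\ne0$ in the multiplicative model). Let $G_\gamma=\partial_zS$ be the Cauchy transform.

* In the additive model, $\partial_\gamma S=-\frac12G_\gamma^2$, and $G_\gamma$ is $(s-|\gamma|)^{-1}$-Lipschitz. Put $\Phi_\gamma(z)=z+(\gamma-\gamma_0)G_{\gamma_0}(z)$.
* In the multiplicative model, $\partial_\gamma S=-\frac12zG_\gamma(zG_\gamma-1)$, and $zG_\gamma$ is $(s-|\gamma|)^{-1}$-Lipschitz in $\log z$. Put $\Phi_\gamma(z)=z\exp\{(\gamma-\gamma_0)(zG_{\gamma_0}(z)-\frac12)\}$ and $\Phi_\gamma(0)=0$.

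In both models $\mu_\gamma=(\Phi_\gamma)_*\mu_{\gamma_0}$ whenever $|\gamma_0|<s$ and $|\gamma|\le s$.

The additive case is [HH, Conjecture 2.1]. The push-forward from $\gamma_0=0$ was known in the additive model [Z, BYZ], and for unitary $a$ in the multiplicative model [HH2].

Hall and Ho also predicted that individual zeros follow $\Phi_\gamma$. We prove this on average over the direction of time.

**Theorem 4.** Let $|\gamma_0|<s_1<s$. In the multiplicative model assume $\mu_{\gamma_0}(\{0\})=0$. Follow the zeros $z_j(t,\alpha)$ of $q_{\gamma_0+te^{i\alpha}}$ continuously for $0\le t\le t_\alpha$, where $|\gamma_0+t_\alpha e^{i\alpha}|=s_1$. Almost surely, for every $c>0$,
$$\int_0^{2\pi}\frac1N\#\Big\{j:\sup_{t\le t_\alpha}\big|z_j(t,\alpha)-\Phi_{\gamma_0+te^{i\alpha}}(z_j(0,\alpha))\big|>c\Big\}\,d\alpha\longrightarrow0.$$

**Theorem 5 (universality).** Let $(\xi_{ij})_{i,j\ge1}$ be i.i.d. real or complex variables with mean $0$ and variance $1$, and let $Y_N=\sqrt{s/N}\,(\xi_{ij})_{i,j\le N}$. Let $A_N$ be deterministic and converge in $*$-moments to $a$. For every $|\gamma_1|\le s$, the empirical zero measure of $e^{-\gamma_1\partial_z^2/2N}\det(z-A_N-Y_N)$ converges almost surely to the measure $\mu_{\gamma_1}$ of the additive model.

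### The idea

The starting point is the mechanism behind the push-forward theorem of Belinschi, Yin and Zhong [BYZ, §4], which builds on [Z]. After Hermitian regularisation, the gradient $p$ of the potential is constant along the lines $\gamma\mapsto\lambda+\gamma p$, and this structure survives removal of the regularisation.

These lines are *complex* lines in the $(z,\gamma)$ space, and $S$ is harmonic on each of them. On the other hand, $\frac1N\log|q_\gamma(z)|^2$ is subharmonic on each of them. The second-moment identity bounds it above by $S$ asymptotically, and equality holds at $\gamma=\gamma_0$. The maximum principle then forces equality on the whole line.

When $|\gamma_0|=s$, we first move into the interior of a larger disc. For this we use the holomorphic Gaussian rotation and a Cartan-type argument, both taken from [CKMYZ]. The identities (2.5) below are finite-$N$ forms of the PDEs in [DHK, HH2]. Upper bounds from second moments and concentration are also used in [A].

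## 2. A common framework

**Conventions.** The trace $\operatorname{tr}$ is normalised, and $u_\pm=\max(\pm u,0)$. Estimates are uniform for $s$ in a compact subset of $(0,\infty)$, for $|\gamma|\le s$, and for $w$ in a bounded set. Constants may depend on these sets and on $m$, but never on $N$, $A$ or the regularisation $\eta\in(0,2]$. We take $N$ large when needed. We write $X^{s,\gamma}$ for $X_1$.

Put $K=(I+AA^*)^{-1/2}$ and use the following notation.

| | $\iota$ | $\hat X$ | $Y\star X$ | $T_wX$ | $z$ | $(P,Q)$ |
|---|---|---|---|---|---|---|
| additive | $0$ | $I$ | $Y+X$ | $X-wI$ | $w$ | $(KA,\,K)$ |
| multiplicative | $1$ | $X$ | $YX$ | $e^{-w}X$ | $e^{w+\gamma/2}$ | $(K,\,-KA)$ |

In both models $dX=\hat X\,dZ$ and $PP^*+QQ^*=I$.

### Changing the parameters

Let $\partial,\bar\partial$ be the complex derivatives on $M_N(\mathbb C)$, and let $E_{ij}$ be the matrix units. Define $Dg=\partial g[\hat X]$ and
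$$Lg=\frac1{2N}\sum_{i,j}\partial^2g[\hat XE_{ij},\hat XE_{ji}],\qquad L_0g=\frac1N\sum_{i,j}\partial\bar\partial g[\hat XE_{ij},\hat XE_{ij}].$$
These operators commute with $g\mapsto g\circ T_w$. The generator of $X_t$ is $\mathcal G_{s,\gamma}=sL_0+\gamma L+\bar\gamma\bar L$.

If $g$ is smooth and all its derivatives have polynomial growth, then
$$\partial_s\,\mathbb Eg(X^{s,\gamma})=\mathbb E\,L_0g(X^{s,\gamma}),\qquad \partial_\gamma\,\mathbb Eg(X^{s,\gamma})=\mathbb E\,Lg(X^{s,\gamma}),\tag{2.1}$$
and likewise for $\partial_{\bar\gamma}$ and $\bar L$, up to the boundary $|\gamma|=s$.

To see this, put $\mathcal P_{s,\gamma}g(Y)=\mathbb Eg(Y\star X^{s,\gamma})$, so that $\mathcal P_{ts,t\gamma}$ is the semigroup of $X_t$. Since $\sum E_{ij}\otimes E_{ji}$ commutes with every $Y\otimes Y$, the operators $L,\bar L$ commute with right translations, and hence with $\mathcal P_{s,\gamma}$. So does the generator, and therefore so does $L_0$. For parameter pairs $b,b'$, Duhamel's formula now gives
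$$\mathcal P_{b'}g-\mathcal P_bg=\int_0^1\mathcal P_{tb'}\mathcal P_{(1-t)b}(\mathcal G_{b'}-\mathcal G_b)g\,dt.$$
Letting $b'\to b$ proves (2.1).

### The heat flow

Let $\mathcal M$ be the span of the minors of $X$, including the constant $1$. Its elements satisfy $\partial_{ij}\partial_{kl}F=-\partial_{il}\partial_{kj}F$. Hence on $\mathcal M$,
$$LF=-\tfrac1{2N}\partial^2F[\hat X,\hat X]=-\tfrac1{2N}(D^2-\iota D)F\in\mathcal M.$$
By Cauchy–Binet, $\det(P+QT_wX)\in\mathcal M$, and $D$ acts on this function as $-\partial_w$. Define
$$F_{w,\gamma}(X)=e^{(\gamma-\gamma_0)L}\det(P+QT_wX)=e^{-\frac{\gamma-\gamma_0}{2N}(\partial_w^2+\iota\partial_w)}\det(P+QT_wX),\tag{2.2}$$
$$V(w,\gamma;X)=\tfrac1N\log|F_{w,\gamma}(X)|^2.$$
The function $F$ is entire in $(w,\gamma,X)$ and does not depend on $s$. With $c_A=\operatorname{tr}\log(I+AA^*)$,
$$\tfrac1N\log|q_\gamma(z)|^2=V(w,\gamma;X^{s,\gamma_0})+\iota\log|z|^2+c_A.\tag{2.3}$$
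This is immediate in the additive model. In the multiplicative model, compare coefficients using $\mathcal Hz^{N-k}=\frac{k(N-k+1)}{2N}z^{N-k}$ and $(\partial_w^2+\partial_w)e^{-kw}=k(k-1)e^{-kw}$.

For holomorphic $F$ we have $L|F|^2=(LF)\bar F$. By (2.1), for $F\in\mathcal M$ the quantity $\mathbb E|(e^{(\gamma-c)L}F)(X^{s,c})|^2$ is therefore independent of $c$. This gives the Hall–Ho identity
$$\mathbb E|F_{w,\gamma}(X^{s,\gamma_0})|^2=\mathbb E|\det(P+QT_wX^{s,\gamma})|^2,\qquad|\gamma|,|\gamma_0|\le s.\tag{2.4}$$

### The regularised potential

Put
$$W=P+QX,\quad R=(WW^*+\eta^2)^{-1},\quad \Gamma=W^*RQ,\quad f_\eta(X)=\operatorname{tr}\log(WW^*+\eta^2).$$
Note that $f_0(T_wX)=V(w,\gamma_0;X)$. For $\eta>0$, differentiation gives
$$\partial f_\eta[H]=\operatorname{tr}\Gamma H,\qquad\partial^2f_\eta[H,H']=-\operatorname{tr}\Gamma H\Gamma H',$$
$$\partial\bar\partial f_\eta[H,H]=\eta^2\operatorname{tr}\big((W^*W+\eta^2)^{-1}H^*Q^*RQH\big)\ge0.$$
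So $f_\eta$ is plurisubharmonic. Summing over matrix units gives the exact identities
$$Lf_\eta=-\tfrac12(Df_\eta)^2,\qquad L_0f_\eta=\eta^2\operatorname{tr}R\cdot\operatorname{tr}(\hat X^*Q^*RQ\hat X).\tag{2.5}$$

Say that $g$ has *size* $\ell$ if $\|\nabla g(X)\|_{HS}\le\ell N^{-1/2}(1+\|X\|)$. Up to sign, $W^*R$ is a block of the resolvent at $i\eta$ of $\begin{pmatrix}0&W\\W^*&0\end{pmatrix}$. Hence $f_\eta\circ T_w$ has size $C\eta^{-1}$ and $(Df_\eta)\circ T_w$ has size $C\eta^{-2}$.

**Lemma 6.** Let $\Lambda=1+\sup_{t\le1}(\|X_t\|+\|\hat X_t^{-1}\|)$. Then $\|\Lambda\|_{kN}\le C_k$ for every $k\ge1$. If $g$ is real, is as in (2.1), and has size $\ell$, then the martingale $\mathfrak m_t=\mathbb E[g(X_1)\mid\mathcal F_t]$ satisfies
$$\langle\mathfrak m\rangle_1\le C\ell^2\Lambda^4N^{-2},\qquad\|g(X_1)-\mathbb Eg(X_1)\|_m\le C\ell/N.$$

*Proof.* For a unit row vector $v$, the process $r_t=1+|vX_t|^2$ has drift in $[0,sr_t]$ and quadratic variation rate at most $4sr_t^2/N$. Itô's formula gives $\mathbb Er_1^n\le2^ne^{sn+2sn^2/N}$. Take $n=kN$, apply Doob's inequality, and sum over a $\frac12$-net of the sphere with at most $5^{2N}$ points. This bounds $\sup_t\|X_t\|$. In the multiplicative model, $e^{-\gamma t}(X_t^{-1})^T$ solves the same equation as $X_t$, driven by $-Z^T$, which has the law of $Z$. This bounds the inverse.

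Next, $\mathfrak m_t=(\mathcal P_{(1-t)s,(1-t)\gamma}g)(X_t)$. Differentiating under the expectation shows that $\mathcal P_{(1-t)s,(1-t)\gamma}g$ has size $C\ell$. Itô's formula gives the bound on $\langle\mathfrak m\rangle_1$, and the Burkholder–Davis–Gundy inequality gives the last claim. ∎

### Holomorphic rotation

Let $Z,Z'$ be independent with parameters $(s,\gamma)$. For $\theta\in\mathbb C$, let $X^\theta$ be the time-one solution driven by $Z\cos\theta+Z'\sin\theta$. Computing covariances gives
$$X^\theta\overset{d}{=}X^{s\cosh(2\operatorname{Im}\theta),\,\gamma}.\tag{2.6}$$
The map $\theta\mapsto X^\theta$ has an entire version. This is clear in the additive model. In the multiplicative model, expand $X^\theta$ in iterated Itô integrals. The $n$th term is a polynomial in $\cos\theta,\sin\theta$, with expected squared Hilbert–Schmidt norm $N(s\cosh(2\operatorname{Im}\theta))^n/n!$. So the series converges almost surely in $L^2_{\rm loc}(d^2\theta)$, and hence locally uniformly.

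## 3. Removing the regularisation

Put $\Psi_s^\eta(w,\gamma)=\mathbb Ef_\eta(T_wX^{s,\gamma})$ and $U_s=\Psi^0_s$.

**Proposition 7.** For $0\le\eta,\kappa\le2$,
$$|\Psi_s^\eta|\le C,\qquad0\le\Psi^\eta_{s+\kappa}-\Psi^\eta_s\le C\sqrt\kappa,\qquad0\le\Psi_s^\eta-U_s\le C\sqrt\eta.$$

*Proof.* The upper bound $\Psi_s^\eta\le C$ follows from Lemma 6. Monotonicity in $s$ follows from (2.1) and $L_0f_\eta\ge0$, and passes to $\eta=0$ by monotone convergence.

Let $\eta>0$ and evaluate everything at $X=T_wX^{s,\gamma}$. Since $P=W-QX$,
$$I=PP^*+QQ^*\le2WW^*+2QXX^*Q^*+QQ^*\le2WW^*+C\Lambda^2Q\hat X\hat X^*Q^*.$$
Take the trace against $R$ and multiply by $\eta^2\operatorname{tr}R$. With $y=\eta\operatorname{tr}R$, identity (2.5) gives $y^2\le2\eta y+C\Lambda^2L_0f_\eta$. Hence
$$\partial_\eta f_\eta=2y\le4\eta+C\Lambda\sqrt{L_0f_\eta}\le C\Lambda^2+L_0f_\eta.$$
Taking expectations, $\partial_\eta\Psi_s^\eta\le C+\partial_s\Psi_s^\eta$. So $\frac d{dt}\Psi^t_{s+\eta-t}\le C$, and $\Psi_s^\eta\le\Psi^t_{s+\eta-t}+C\eta\le\Psi^t_{s+\eta}+C\eta$ for $0<t<\eta$. Letting $t\downarrow0$,
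$$\Psi_s^\eta\le U_{s+\eta}+C\eta.\tag{3.1}$$
Since $f_1\ge0$, it follows that $U_{s+2}\ge U_{s+1}\ge-C$.

The function $\theta\mapsto\mathbb Ef_\eta(T_wX^\theta)$ is subharmonic and depends only on $\operatorname{Im}\theta$. So $k(y)=\Psi^\eta_{s\cosh2y}$ is convex in $y\in\mathbb R$. Let $y_1>0$ satisfy $s\cosh2y_1=s+2$. The slope of $k$ on $[0,y_1]$ is at most
$$k(y_1+1)-k(y_1)\le C-U_{s+2}\le C.$$
Since $s(\cosh2y-1)\ge2sy^2$, the second claim follows, and so does $\Psi_s^\eta\ge-C$. Both pass to $\eta=0$. The third claim now follows from (3.1). ∎

From now on,
$$\epsilon=N^{-1/13},\qquad\Psi_s:=\Psi_s^{\epsilon^2},\qquad\text{so that }0\le\Psi_s-U_s\le C\epsilon.$$

**Proposition 8.** For $|\gamma|,|\gamma_0|\le s$,
$$\|V(w,\gamma_0;X^{s,\gamma_0})-\Psi_s(w,\gamma_0)\|_m\le C\epsilon,\tag{3.2}$$
$$\mathbb E|F_{w,\gamma}(X^{s,\gamma_0})|^2\le e^{N(\Psi_s(w,\gamma)+C\epsilon)}.\tag{3.3}$$
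Consequently, by Markov's inequality,
$$\big\|\big(V(w,\gamma;X^{s,\gamma_0})-\Psi_s(w,\gamma)\big)_+\big\|_m\le C\epsilon.\tag{3.4}$$

*Proof.* For (3.2), evaluate at $T_wX^{s,\gamma_0}$ and let $\sigma_i$ be the singular values of $W$. For $0<t\le1$,
$$\tfrac{\log2}N\,\mathbb P(\sigma_{\min}\le t)\le\Psi_s^t-U_s\le C\sqrt t.$$
Hence $\|\log(1+\sigma_{\min}^{-2})\|_{2m}\le C\log N$. For $\eta\le1$ put
$$n_\eta=f_{2\eta}-f_\eta=\frac1N\sum_i\log\Big(1+\frac{3\eta^2}{\sigma_i^2+\eta^2}\Big).$$
The $i$th logarithm is at least $\log(1+\eta^2/\sigma_i^2)$ if $\sigma_i\ge\eta$, and at least $\frac12$ otherwise. Therefore
$$0\le f_\eta-f_0\le n_\eta\big(1+2\log(1+\sigma_{\min}^{-2})\big).$$
By Lemma 6 and Proposition 7, both $\|n_\eta\|_{2m}$ and $\|f_\eta-U_s\|_m$ are at most $C(\sqrt\eta+(N\eta)^{-1})$. Taking $\eta=N^{-2/3}$ gives $\|f_0-U_s\|_m\le CN^{-1/3}\log N$, which implies (3.2).

For (3.3), take $\eta=\epsilon^2$ and evaluate at $T_wX^{s,\gamma}$. By (2.4) it suffices to bound $\mathbb Ee^{Nf_\eta}$. The exponential supermartingale of $N\mathfrak m_t$ and Lemma 6 give
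$$\mathbb E[e^{Nf_\eta};\Lambda\le\lambda]\le\exp(N\Psi_s+C\lambda^4\eta^{-2}).$$
Since $e^{Nf_\eta}\le(C\Lambda)^{2N}$, we also have
$$\mathbb E[e^{Nf_\eta};\Lambda>\lambda]\le\lambda^{-N}\mathbb E(C\Lambda)^{3N}\le(C'/\lambda)^N.$$
As $\Psi_s\ge-C$, this is at most $e^{N\Psi_s}$ for a large constant $\lambda$. Finally, $\eta^{-2}\le N\epsilon$. ∎

## 4. Characteristic lines at finite $N$

**Proposition 9.** Let $p=\partial_w\Psi_s$. Then $|p|\le C$, and $\Psi_s$ is $C$-Lipschitz in $(w,\gamma)$. If $|\gamma|,|\gamma+\beta|\le s$ and $p_0=p(w,\gamma)$, then
$$\Psi_s(w+\beta p_0,\gamma+\beta)=\Psi_s(w,\gamma)+\operatorname{Re}(\beta p_0^2)+O(\epsilon),\tag{4.1}$$
$$p(w+\beta p_0,\gamma+\beta)=p_0+O(\epsilon).\tag{4.2}$$
If $|\gamma|<s$, then
$$|p(w,\gamma)-p(w',\gamma)|\le\frac{|w-w'|}{s-|\gamma|}+C\epsilon.\tag{4.3}$$

*Proof.* Write $\Psi=\Psi_s$ and $\eta=\epsilon^2$. Put $\phi=-(Df_\eta)(T_wX^{s,\gamma})$, so that $p=\mathbb E\phi$. By (2.1) and (2.5),
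$$\partial_\gamma\Psi=-\tfrac12p^2+\mathcal R,\qquad\mathcal R=-\tfrac12\mathbb E(\phi-p)^2.\tag{4.4}$$
Lemma 6 gives $\|\phi-p\|_2\le C\eta^{-2}/N$, and the size bound gives $|\nabla_w\phi|\le C\eta^{-2}\Lambda^2$. Hence
$$|\mathcal R|+|\nabla_w\mathcal R|\le C\eta^{-4}/N=C\epsilon^5,\qquad|\nabla_wp|\le C\epsilon^{-4}.\tag{4.5}$$
Since $\Psi$ is real, differentiating (4.4) and its conjugate in $w$ gives
$$p_\gamma=-p\,p_w+O(\epsilon^5),\qquad p_{\bar\gamma}=-\bar p\,p_{\bar w}+O(\epsilon^5).$$

Solve $\dot w(t)=\beta\,p(w(t),\gamma+t\beta)$ with $w(0)=w$. While $w(t)$ stays in a fixed bounded set, the chain rule gives
$$\tfrac d{dt}p=O(\epsilon^5),\qquad\tfrac d{dt}\Psi=\operatorname{Re}(\beta p^2)+O(\epsilon^5)$$
along the curve. Suppose $|\beta p_0|$ is at most a fixed constant. By continuity, the solution then exists up to time $1$ for large $N$, and
$$w(1)=w+\beta p_0+O(\epsilon^5),\qquad p(w(1),\gamma+\beta)=p_0+O(\epsilon^5),$$
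$$\Psi(w(1),\gamma+\beta)=\Psi(w,\gamma)+\operatorname{Re}(\beta p_0^2)+O(\epsilon^5).\tag{4.6}$$

We first use this to bound $p_0$. We may assume $|p_0|\ge1/s$. Take $|\beta|=1/|p_0|\le s$, with direction within $\pi/3$ of that of $-\gamma$ (any direction if $\gamma=0$). Then
$$|\gamma+\beta|^2\le|\gamma|^2-|\gamma||\beta|+|\beta|^2\le s^2.$$
Some direction in this arc has $|\operatorname{Re}(\beta p_0^2)|\ge|p_0|/2$. Since $|\Psi|\le C$, (4.6) gives $|p_0|\le C$.

The Lipschitz bound follows from this and (4.4). Now (4.6) applies to every admissible $\beta$. It gives (4.1), and together with (4.5) it gives (4.2).

For (4.3), put $p_0'=p(w',\gamma)$ and suppose $|p_0-p_0'|>|w-w'|/(s-|\gamma|)$. Then $\beta=-(w-w')/(p_0-p_0')$ is admissible, and $w+\beta p_0=w'+\beta p_0'$. Applying (4.2) to both lines gives $|p_0-p_0'|\le C\epsilon$. ∎

## 5. Proof of Theorem 1

We need two deterministic lemmas.

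**Lemma 10.** Let $u$ be subharmonic on $\mathbb C$.

(a) Let $\kappa>0$ and $|b|\le r-\kappa$. There is a probability measure $\omega$ on $\{|\zeta|<r\}$, depending only on $b$ and $r$, such that
$$\int_{|\zeta|<r}u_-\,d^2\zeta\le4\pi r^4\kappa^{-2}\Big(u_-(b)+\int u_+\,d\omega\Big).$$

(b) For every $m\ge1$,
$$\|u_-\|_{L^m[-1,1]}\le C_m\Big(u_-(i)+\int_0^{2\pi}u_+(4e^{i\alpha})\,d\alpha\Big).$$

*Proof.* (a) Let $\omega$ be the image of normalised area under an automorphism of the disc that sends $0$ to $b$. Then $u(b)\le\int u\,d\omega$, and $\omega$ has density at least $\kappa^2/(4\pi r^4)$.

(b) On $|\zeta|<4$, write $u=H[u]-\int\mathsf g(\cdot,\zeta)\,d\varpi(\zeta)$. Here $H$ is the Poisson integral, $\mathsf g\ge0$ is the Green function, and $\varpi$ is the Riesz measure. Harnack's inequality gives $H[u_-]\le CH[u_-](i)$ on $[-1,1]$. The formula for $\mathsf g$ gives
$$\|\mathsf g(\cdot,\zeta)\|_{L^m[-1,1]}\le C_m(4-|\zeta|)\le C_m'\,\mathsf g(i,\zeta).$$
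By Minkowski's inequality, $\|u_-\|_{L^m[-1,1]}$ is at most a constant times
$$H[u_-](i)+\int\mathsf g(i,\zeta)\,d\varpi(\zeta)=H[u_+](i)-u(i).\qquad∎$$

**Lemma 11 (locality of the heat flow).** Fix $X$ and $0<\rho\le1$.

(a) For all $w,\gamma,\beta\in\mathbb C$,
$$V(w,\gamma+\beta)\le\max_{|w'-w|\le\rho}V(w',\gamma)+6|\beta|\rho^{-2}+2/N.$$

(b) If $N$ is large and $|\beta|\le N^{-6}$, every zero of $F_{\cdot,\gamma+\beta}$ is within $N^{-2}$ of a zero of $F_{\cdot,\gamma}$.

*Proof.* Put $\Pi(x)=F_{w+x,\gamma}$. By (2.2), with $\xi$ a standard real Gaussian,
$$F_{w,\gamma+\beta}=\mathbb E_\xi\,\Pi(x),\qquad x=\sqrt{-\beta/N}\,\xi-\iota\beta/(2N).$$
The function $\Pi$ is a polynomial of degree at most $N$ in $\zeta$, where $\zeta=x$ in the additive model and $\zeta=e^{-x}-1$ in the multiplicative model. In both cases the image of $\{|x|\le\rho\}$ contains $\{|\zeta|\le\rho/2\}$, and $1+2|\zeta|/\rho\le e^{2|x|/\rho}$ for all $x$.

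The Bernstein–Walsh inequality gives $|\Pi(x)|\le e^{2N|x|/\rho}\max_{|x'|\le\rho}|\Pi(x')|$. Also $\mathbb E_\xi e^{2N|x|/\rho}\le2e^{3N|\beta|/\rho^2}$. This proves (a).

If $\Pi$ has no zero in $|x|\le\rho$, factoring it gives $|\Pi(x)/\Pi(0)-1|\le e^{2N|x|/\rho}-1$. For $\rho=N^{-2}$ and $|\beta|\le N^{-6}$, the exponent is at most $2N^{-1/2}|\xi|+N^{-4}$. So $\mathbb E_\xi\Pi(x)\ne0$ for large $N$. This proves (b). ∎

**Proposition 12.** Put $\delta=\epsilon^{1/11}=N^{-1/143}$. For every $r>0$ and all $|\gamma_0|,|\gamma_1|\le s$,
$$\Big\|\int_{|w|\le r}\big|V(w,\gamma_1;X^{s,\gamma_0})-\Psi_s(w,\gamma_1)\big|\,d^2w\Big\|_m\le C\delta.$$

*Proof.* Fix $|w_1|\le r$ and put
$$\psi=\Psi_s(w_1,\gamma_1),\qquad v(X)=\max_{|w-w_1|\le2\delta}V(w,\gamma_1;X)-\psi.$$
By Propositions 7 and 9,
$$|\Psi_{s'}(w,\gamma_1)-\psi|\le C\delta\qquad\text{for } s\le s'\le s\cosh8\delta,\quad |w-w_1|\le5\delta.\tag{5.1}$$

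*Step 1: upper bound.* The sub-mean inequality for $|F|^2$ gives
$$e^{Nv}\le\frac{e^{-N\psi}}{\pi\delta^2}\int_{|w-w_1|\le3\delta}|F_{w,\gamma_1}|^2\,d^2w.$$
By (3.3), (5.1) and Markov's inequality,
$$\|v_+(X^{s',\gamma_0})\|_m\le C\delta\qquad\text{for }s\le s'\le s\cosh8\delta.\tag{5.2}$$

*Step 2: lower bound at a slightly larger variance.* Let $s'=s\cosh2\delta$, $X'=X^{s',\gamma_0}$ and $p_1=\partial_w\Psi_{s'}(w_1,\gamma_1)$. Restrict $V$ to the characteristic line through $(w_1,\gamma_1)$:
$$u(\gamma)=V\big(w_1+(\gamma-\gamma_1)p_1,\gamma;X'\big)-\Psi_{s'}(w_1,\gamma_1)-\operatorname{Re}\big((\gamma-\gamma_1)p_1^2\big).$$
The line is deterministic, and $u$ is subharmonic in $\gamma$.

By (4.1) and (3.4), $\|u_+(\gamma)\|_m\le C\epsilon$ for all $|\gamma|\le s'$. By (4.1) and (3.2), $\|u(\gamma_0)\|_m\le C\epsilon$. Since $s'-|\gamma_0|\ge2s\delta^2$, Lemma 10(a) and Minkowski's inequality give
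$$\Big\|\int_{|\gamma|<s'}u_-\,d^2\gamma\Big\|_m\le C\epsilon\delta^{-4}.$$

For large $N$, the disc $|\gamma-\gamma_1|\le\delta^3$ lies in $\{|\gamma|<s'\}$, and $|(\gamma-\gamma_1)p_1|\le\delta$ on it. Lemma 11(a) with $\rho=\delta$ gives $u(\gamma)\le v(X')+C\delta$ on this disc. Averaging over the disc,
$$\|v_-(X')\|_m\le C\delta+C\epsilon\delta^{-10}\le C\delta.\tag{5.3}$$

*Step 3: return to variance $s$.* Use the rotation (2.6) with parameters $(s,\gamma_0)$, and put $\tilde u(\zeta)=v(X^{\delta\zeta})$. This is an upper semicontinuous supremum of subharmonic functions, so it is subharmonic.

On $|\zeta|=4$, its positive part is controlled by (5.2). At $\zeta=i$, its negative part is controlled by (5.3). For real $x$, $\tilde u(x)$ has the law of $v(X^{s,\gamma_0})$. Lemma 10(b) therefore gives
$$\mathbb E\,v_-(X^{s,\gamma_0})^m=\tfrac12\,\mathbb E\int_{-1}^1\tilde u_-(x)^m\,dx\le C\delta^m.$$

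*Step 4: from the maximum to the integral.* Write $V=V(\cdot,\gamma_1;X^{s,\gamma_0})$, and let $w^*$ attain the maximum that defines $v$. The sub-mean inequality on the disc of radius $3\delta$ about $w^*$ gives
$$\int_{|w-w_1|\le\delta}(V-\psi)_-\,d^2w\le9\pi\delta^2v_-+\int_{|w-w_1|\le5\delta}(V-\psi)_+\,d^2w.\tag{5.4}$$
By Step 3, (3.4) and (5.1), the integral of $|V-\Psi_s|$ over $|w-w_1|\le\delta$ has $L^m$ norm at most $C\delta^3$. Cover $\{|w|\le r\}$ by $O(\delta^{-2})$ such discs. ∎

*Proof of Theorem 1.* We have (2.3), and similarly
$$\mathbb E\tfrac1N\log|\det(z-M_{\gamma_1})|^2=U_s(w,\gamma_1)+\iota\log|z|^2+c_A.$$
So the difference in Theorem 1 equals $\frac1{4\pi}\int\nabla^2\varphi\,(V-U_s)\,d^2z$. The support of $\nabla^2\varphi$ is the image of a bounded set of $w$. Proposition 12 and $|\Psi_s-U_s|\le C\epsilon$ give the bound for large $N$. For bounded $N$ the bound is trivial. ∎

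## 6. Proofs of Theorems 2 and 3

We use one known result from free probability. If $A_N$ is deterministic, uniformly bounded and converges in $*$-moments to $a$, then the expected joint $*$-moments of $(A_N,X^{s,\gamma})$ converge to those of the free pair $(a,x_\gamma)$. In the additive model this is Voiculescu's theorem [V]. In the multiplicative model it follows from the convergence of $X^{s,\gamma}$ proved in [BCC], its invariance under unitary conjugation, and [V].

The bound on $\|A_N\|$ can be dropped. Indeed, $A_N'=A_N1_{[0,\|a\|+1]}(|A_N|)$ satisfies $\operatorname{tr}|A_N-A_N'|^k\to0$ for every $k$, and Hölder's inequality applies.

*Proof of Theorem 2.* First let $A_N$ be deterministic, and fix $\eta>0$. Then
$$f_\eta(T_wX^{s,\gamma})=\operatorname{tr}\log\big(|z|^{-2\iota}(z-M_\gamma)(z-M_\gamma)^*+\eta^2(I+A_NA_N^*)\big)-c_{A_N}.$$
The matrix inside the logarithm is a $*$-polynomial in $(A_N,X^{s,\gamma})$ and is at least $\eta^2$. Its expected spectral measure converges in moments to a compactly supported measure. The same holds for $I+A_NA_N^*$. Hence $\Psi_s^\eta$ converges to the corresponding expression in $(a,x_\gamma)$.

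By multiplicativity of the Fuglede–Kadison determinant, this expression decreases as $\eta\downarrow0$ to
$$U_\infty(w,\gamma):=S(z,\gamma)-\iota\log|z|^2-c_a.$$
Proposition 7 is uniform in $N$, so $U_s\to U_\infty$ and $\Psi_s\to U_\infty$. By Proposition 9 the convergence is locally uniform on $\mathbb C\times\{|\gamma|\le s\}$, and $U_\infty$ is locally Lipschitz. So the expectation in Theorem 1 tends to $\int\varphi\,d\mu_{\gamma_1}$.

Now apply Theorem 1 conditionally on $A_N$, with $m=286$. Its constant does not depend on $A_N$. Markov's inequality and Borel–Cantelli give $\int\varphi\,d\nu_{\gamma_1}\to\int\varphi\,d\mu_{\gamma_1}$ almost surely. Countably many admissible $\varphi$ are dense in $C_0(\mathbb C)$, and $\mu_{\gamma_1}$ is a probability measure, so the convergence is weak. The eigenvalue statement is the case $\gamma_0=\gamma_1$. ∎

*Proof of Theorem 3.* Let $\Omega=\mathbb C\times\{|\gamma|<s\}$. By (4.2) and (4.3), on compact subsets of $\Omega$,
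$$|p(w,\gamma)-p(w',\gamma')|\le C(|w-w'|+|\gamma-\gamma'|+\epsilon).\tag{6.1}$$
By Arzelà–Ascoli, and since $\Psi_s\to U_\infty$, the functions $p$ converge locally uniformly to $p_\infty=\partial_wU_\infty$. By (4.4), $U_\infty$ is $C^1$ and $\partial_\gamma U_\infty=-\frac12p_\infty^2$. By (4.3), $p_\infty(\cdot,\gamma)$ is $(s-|\gamma|)^{-1}$-Lipschitz. We have $p_\infty=G_\gamma$ in the additive model and $p_\infty=zG_\gamma-1$ in the multiplicative model. Changing variables from $w$ to $z$ gives the stated PDEs and Lipschitz bounds.

In the coordinate $w$, the measure $\mu_\gamma$ has the bounded density $\varrho=\pi^{-1}\partial_{\bar w}p_\infty$. Along a segment $\gamma_0+t\beta$ in the open disc, $\partial_tU_\infty=-\operatorname{Re}(\beta p_\infty^2)$. Applying $\pi^{-1}\partial_w\partial_{\bar w}$ gives
$$\partial_t\varrho+\operatorname{div}(\varrho\,\beta p_\infty)=0.$$
This is a continuity equation with a Lipschitz velocity field, so $\varrho$ is transported by the flow of that field. By (4.2) the flow is $w\mapsto w+t\beta p_\infty(w,\gamma_0)$, which is $\Phi_{\gamma_0+t\beta}$ in the coordinate $z$.

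In the multiplicative model this argument takes place on $\mathbb C/2\pi i\mathbb Z$. It shows that the mass of $\mathbb C\setminus\{0\}$ is conserved, and hence so is the mass at $0$. Finally, $U_\infty$ is continuous up to $|\gamma|=s$, so $\mu_\gamma$ is weakly continuous there. Dominated convergence extends the push-forward formula to the boundary. ∎

## 7. Proof of Theorem 4

We work conditionally on $A_N$ and in the coordinate $w$. Outside a discrete set of $\gamma$, the zeros $w_j(\gamma)$ of $F_{\cdot,\gamma}$ are locally holomorphic with constant multiplicities. So only finitely many directions $\alpha$ are exceptional. A bounded set contains $O(N)$ zeros.

Fix $r$. Take a smooth cutoff $0\le\chi\le1$, compactly supported in $\Omega$ and equal to $1$ on $\{|w|\le r'\}\times\{|\gamma|\le s_1\}$, where $r'$ is large in terms of $r$ and $s$. Let $\tilde p$ be $p$ mollified in $(w,\gamma)$ at scale $h=\delta^{1/4}$. By (6.1), near the support of $\chi$ we have $|\tilde p-p|\le Ch$ and $\|\tilde p\|_{C^2}\le Ch^{-2}$.

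For a real locally integrable function $g$, define, with distributional derivatives,
$$\mathcal E(g)=\int\chi\,\big(|\tilde p|^2g_{w\bar w}+\tilde p\,g_{w\bar\gamma}+\overline{\tilde p}\,g_{\gamma\bar w}+g_{\gamma\bar\gamma}\big).$$
Integration by parts and Proposition 12 give $\|\mathcal E(V)-\mathcal E(\Psi_s)\|_m\le Ch^{-2}\delta$.

Write $\Psi=\Psi_s$. From (4.4) and (4.5),
$$\Psi_{\gamma\bar w}=-p\Psi_{w\bar w}+O(\epsilon^5),\qquad\Psi_{\gamma\bar\gamma}=|p|^2\Psi_{w\bar w}+\mathcal R_{\bar\gamma}+O(\epsilon^5).$$
Integrate the term $\mathcal R_{\bar\gamma}$ by parts. Since $\Psi_{w\bar w}\ge0$ and $\int\chi\Psi_{w\bar w}=\int\chi_{w\bar w}\Psi\le C$,
$$\mathcal E(\Psi)=\int\chi\,|\tilde p-p|^2\Psi_{w\bar w}+O(\epsilon^5)=O(h^2).$$

Since $V$ is plurisubharmonic, the integrand of $\mathcal E(V)$ is a positive measure. Computing it from the terms $\frac1N\log|w-w_j(\gamma)|^2$ gives
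$$\frac{\mathcal E(V)}\pi\ge\mathcal J:=\frac1N\int\sum_j\chi(w_j,\gamma)\,\big|w_j'(\gamma)-\tilde p(w_j,\gamma)\big|^2\,d^2\gamma.$$
Thus $\|\mathcal J\|_m\le C\delta^{1/2}$ for every $m$, and $\mathcal J\log N\to0$ almost surely.

Along the ray of direction $\alpha$, put $I_j(\alpha)=\int_{N^{-6}}^{t_\alpha}\chi\,|w_j'-\tilde p|\,dt$. Cauchy–Schwarz in polar coordinates gives
$$\frac1N\int_0^{2\pi}\sum_jI_j(\alpha)\,d\alpha\le C(\mathcal J\log N)^{1/2}\longrightarrow0.\tag{7.1}$$
For $t\le N^{-6}$, Lemma 11(b) confines each zero to one component of the union of the discs of radius $N^{-2}$ about the initial zeros. So it moves by $O(1/N)$.

For a zero with $|w_j(\gamma_0)|\le r$, put
$$e_j(t)=w_j(\gamma_0+te^{i\alpha})-w_j(\gamma_0)-te^{i\alpha}p(w_j(\gamma_0),\gamma_0).$$
While $|e_j|\le1$ we have $\chi=1$ at this zero, and (4.2) and (4.3) give
$$|\dot e_j|\le|w_j'-\tilde p|+C|e_j|+Ch.$$
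By Gronwall's inequality, $\min(1,\sup_t|e_j|)\le C(I_j(\alpha)+h)$.

Together with (7.1) and $p\to p_\infty$, this proves the claim for the zeros that start in $|w|\le r$. By Theorem 2, the limiting proportion of the other zeros tends to $0$ as $r\to\infty$. In the multiplicative model we take $|\operatorname{Im}w_j(\gamma_0)|\le\pi$ and use $\mu_{\gamma_0}(\{0\})=0$ here. ∎

## 8. Proof of Theorem 5

Take the additive model with $\gamma_0=0$, and put $V_N(w,\gamma)=V(w,\gamma;Y_N)$.

*Upper bound.* The polynomial $F_{w,\gamma}$ is affine in each matrix entry. Distinct square-free monomials in independent centred variables are orthogonal. Hence $\mathbb E|F_{w,\gamma}(Y_N)|^2=\mathbb E|F_{w,\gamma}(X^{s,0})|^2$, and (3.3) holds for $Y_N$. Apply the sub-mean inequality on polydiscs, respectively discs, of radius $\epsilon$, and then Markov's inequality and Borel–Cantelli. Almost surely,
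$$V_N\le U_\infty+o(1)\quad\text{locally uniformly on }\Omega\text{ and on }\mathbb C\times\{\gamma_1\}.\tag{8.1}$$

*The slice $\gamma=0$.* We use the universality principle of Tao and Vu [TV]. It assumes that $\operatorname{tr}A_NA_N^*$ is bounded and that the spectral measure of $(A_N-z)(A_N-z)^*$ converges for almost every $z$, and both hold here. It concludes that the empirical eigenvalue measures of $A_N+Y_N$ and $A_N+X^{s,0}$ differ by a measure tending to $0$ almost surely.

By Theorem 2, both measures tend to $\mu_0$. Their second moments stay bounded, by Weyl's inequality and the law of large numbers. Hence $V_N(\cdot,0)\to U_\infty(\cdot,0)$ in $L^1_{\rm loc}(\mathbb C)$.

*Maximum principle.* Fix an outcome with these properties. By compactness for plurisubharmonic functions, every subsequence has a further subsequence converging in $L^1_{\rm loc}(\Omega)$ to a plurisubharmonic $V_\infty\le U_\infty$. Along it, $\limsup V_N\le V_\infty$ everywhere, by Hartogs' lemma. So $V_\infty(w,0)=U_\infty(w,0)$ for almost every $w$, and then for every $w$ by upper semicontinuity.

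By the limit of (4.1), every point of $\Omega$ lies on a complex line, parametrised by $|\gamma|<s$, on which $U_\infty$ is harmonic. On that line $V_\infty-U_\infty$ is subharmonic and nonpositive, and it vanishes at $\gamma=0$. It therefore vanishes identically. Thus $V_N\to U_\infty$ in $L^1_{\rm loc}(\Omega)$.

*The slice $\gamma=\gamma_1$.* Fix $w_1$ and a small $\rho>0$. Average Lemma 11(a) over a closed ball contained in $\Omega\cap\{|w-w_1|<\rho,\ |\gamma-\gamma_1|<\rho^3\}$. This gives
$$\liminf_N\max_{|w-w_1|\le2\rho}V_N(w,\gamma_1)\ge U_\infty(w_1,\gamma_1)-C\rho.$$
Now use (8.1) and (5.4), with $\rho$ in place of $\delta$, and cover $\{|w|\le r\}$ by $O(\rho^{-2})$ discs. We obtain
$$\limsup_N\int_{|w|\le r}|V_N(w,\gamma_1)-U_\infty(w,\gamma_1)|\,d^2w\le C\rho.$$
Let $\rho\to0$ and take Laplacians. ∎
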